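\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{defin}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\sP}{\mathcal{P}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\sW}{\mathcal{W}}
\newcommand{\sD}{\mathcal{D}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\la}{\lambda}
\newcommand{\ra}{\rightarrow}

\title[The period map for $p_g=K^2=1$]{The period map of surfaces with $p_g=K^2=1$, envelopes of plane cubics, and elliptic K3 surfaces.}
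\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Minimal surfaces $S$ with $p_g(S)=K_S^2=1$ are the classical counterexamples to the Torelli theorems. We compute their period map in closed form.

The branch curve of the bicanonical map is the envelope of a one-parameter family of plane cubics. The two Aronhold invariants of this family give the Weierstrass equation of a K3 surface $Y$, and our main theorem says that $S$ and $Y$ have the same integral periods. This decides, by an algebraic criterion, when two such surfaces have the same Hodge structure.

The surfaces $S$ and $Y$ are related by an explicit correspondence, which identifies their zero-cycles. This answers Morrison's question on algebraic K3 partners for the whole moduli space.

We then show that the period map is surjective outside a set of codimension $2$, and we write down the deformations with constant periods of the surfaces with a genus $2$ pencil.
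\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Part I: the Torelli problem for $(1,1)$-surfaces}

\section{Introduction}

A {\bf $(1,1)$-surface} is a minimal complex surface of general type $S$ with $p_g(S)=K_S^2=1$. These surfaces are simply connected, and their moduli space $\fM$ is irreducible of dimension $18$ \cite{cat79,cat80}. The lattice $\Lambda_S:=K_S^\perp\subset H^2(S,\ZZ)$ is isomorphic to the even unimodular lattice $\Lambda$ of signature $(2,18)$. So there is a period map
$$\sP:\fM\ra\fF:=O(\Lambda)\backslash\{[\omega]\in\PP(\Lambda_\CC)\mid \omega^2=0,\ \omega\bar\omega>0\}$$
between two spaces of dimension $18$.

Most of what is known about $\sP$ is negative. Kynev \cite{kynev} found a $(1,1)$-surface for which local Torelli fails. Catanese \cite{cat79,cat80} proved that $\sP$ is generically finite of degree at least $2$. Todorov \cite{todorov} and Usui \cite{usui} exhibited fibres of positive dimension, and the Torelli principle fails for automorphisms as well \cite{dlm}.

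The space $\fF$ is also the moduli space of elliptic K3 surfaces with a section. Hence every $S$ has the periods of some K3 surface. The Hodge conjecture predicts an algebraic correspondence between the two, and the question of finding it goes back to Morrison \cite{morrison}. For Kynev's $12$-dimensional family an algebraic K3 partner is visible, since $S$ is a double covering of a K3 surface. The general $(1,1)$-surface has no such involution.

The starting point of this article is the work of Catanese and Ruhland \cite{cr}, who detect the genus $2$ pencils on $S$ through a family of conics everywhere tangent to part of the branch curve of the bicanonical map. We show that, for \emph{every} $(1,1)$-surface, a family of everywhere tangent cubics detects the whole Hodge structure.

The canonical model $X\subset\PP(1,2,2,3,3)$ of $S$ has equations
\begin{equation}\label{normal}
\begin{aligned}
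f_1&:=z_3^2+2a_1(x)\,vz_4+c_1(x)=0,\\
f_2&:=z_4^2+2a_2(x)\,vz_3+c_2(x)=0
\end{aligned}
\end{equation}
in coordinates $(v,x_2,x_3,z_3,z_4)$. Here $x_1:=v^2$, $x:=(x_1,x_2,x_3)$, the $a_i$ are linear forms and the $c_i$ are cubic forms. We attach to them the {\bf cubic pencil of plane cubics}
\begin{equation}\label{G}
G(s,t;x):=s^3x_1a_1^2+s^2t\,c_1-st^2c_2-t^3x_1a_2^2 .
\end{equation}
Let $I_4,I_6$ be the Aronhold invariants of a ternary cubic, normalized so that their values on $y^2z-x^3-\alpha xz^2-\beta z^3$ are $\alpha,\beta$. Set
\begin{equation}\label{AB}
A(s,t):=\frac{I_4(G)}{(st)^2},\qquad B(s,t):=\frac{I_6(G)}{(st)^3}.
\end{equation}
We write $T(\cdot)$ for the transcendental part of $H^2(\cdot,\QQ)$, and $A_0(\cdot)$ for the Chow group of zero-cycles of degree $0$ with rational coefficients.

\begin{theorem}\label{main}
Let $S$ be any $(1,1)$-surface.

(I) $A$ and $B$ are binary forms of degrees $8$ and $12$, and
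$$\eta^2=\xi^3+A(s,t)\,\xi+B(s,t)$$
is the minimal Weierstrass equation of an elliptic K3 surface $Y$.

(II) Let $\Lambda_Y\subset H^2(Y,\ZZ)$ be the orthogonal complement of the fibre and the zero section. There is a Hodge isometry $\Lambda_S\cong\Lambda_Y$.

Hence the period map is given by \eqref{AB}: two $(1,1)$-surfaces have the same period point if and only if their pairs $(A,B)$ are equivalent under $GL(2,\CC)$.

(III) There is an explicit correspondence $\Gamma$ from $S$ to $Y$ such that $\frac16\Gamma$ induces a Hodge isometry $T(S)\cong T(Y)$, an isomorphism $A_0(S)\cong A_0(Y)$, and an isomorphism of the transcendental Chow motives.

(IV) The complement of $\sP(\fM)$ in $\fF$ has codimension at least $2$.
\end{theorem}

The next two statements follow. The first says that, although the periods do not determine the surface, they determine its motive.

\begin{corollary}\label{motivic}
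Let $S,S'$ be $(1,1)$-surfaces. Every Hodge isometry $T(S)\ra T(S')$ is induced by an algebraic cycle on $S\times S'$ which gives an isomorphism of the transcendental motives. In particular, surfaces in the same fibre of $\sP$ have isomorphic rational Chow motives.
\end{corollary}

\begin{corollary}\label{NS}
For every $n\geq1$ there is a $17$-dimensional family of $(1,1)$-surfaces whose very general member has N\'eron--Severi lattice $\langle1\rangle\oplus\langle-2n\rangle$.
\end{corollary}

An elementary example explains formula \eqref{G}. Two conics $f_1,f_2$ meet in four points. The six lines joining these points form the three singular conics of the pencil, given by the roots of $\det(sf_1-tf_2)$. A function of sum zero on the four points is the same thing as a function on the six lines which takes opposite values on opposite lines.

For a family of such configurations over a curve, this is the tetragonal--trigonal construction of Recillas \cite{recillas}. We apply the same idea to the fibres of the bicanonical map, where the determinant is $-G$. What is special about $(1,1)$-surfaces is that $G$ is also a cubic in $x$. So the surface of lines has a genus one fibration, and we can pass to its Jacobian.

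The proof of (I)--(III) has three steps. First, a comparison of volumes shows that $Y$ is a K3 surface, even when $X$ is singular. Secondly, we compute the action of the correspondence on zero-cycles. Thirdly, vanishing cycles show that the resulting rational isometry is integral.

In Part II we use the formula to prove (IV), and to describe the failure of local Torelli for the surfaces of \cite{cr}. We do not decide whether $\sP$ is surjective, and we do not classify all its fibres of positive dimension.

\section{First steps of the proof of the main Theorem \ref{main}: the cubic pencil of cubics and the K3 surface.}

We use the following known results.

\medskip

{\bf (F1)} \cite{cat79,cat80}. The canonical models of $(1,1)$-surfaces are exactly the surfaces \eqref{normal} which avoid the singular locus of $\PP(1,2,2,3,3)$ and have at most rational double points. The bicanonical map $\phi:X\ra\PP^2$ is given by $x$ and is finite of degree $4$. The canonical curve is $C=\{v=0\}$. For general $S$ the differential of the period map is injective.

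\medskip

{\bf (F2)} (Torelli theorem and surjectivity of periods for K3 surfaces; see \cite{huyK3,miranda}). Let $\sW\subset\CC^{22}$ be the set of pairs of binary forms $(A,B)$ of degrees $8,12$ such that $4A^3+27B^2\not\equiv0$, and such that at no point $A,B$ vanish to orders $\geq4$, $\geq6$ respectively. These are the minimal Weierstrass equations of K3 surfaces. The period map $\sW\ra\fF$ is a surjective morphism whose fibres are the orbits of $GL(2,\CC)$.

\medskip

Let $\sV\cong\CC^{26}$ be the space of quadruples $(a_1,a_2,c_1,c_2)$, and let $\sU\subset\sV$ be the open set giving canonical models. A bar denotes restriction to the line $\{x_1=0\}$. On $\sU$ the binary cubics $\bar c_1,\bar c_2$ have no common root, since $X$ avoids $\{v=z_3=z_4=0\}$.

\begin{lemma}
For every point of $\sV$, $A$ and $B$ are polynomials.
\end{lemma}

\begin{proof}
By symmetry it suffices to show that $t^{d/2}$ divides $I_d(G)$, for $d=4,6$. This is clear if $a_1=0$. Otherwise take $a_1$ as one of three coordinates, set $t=\tau^2$, and substitute $a_1\mapsto\tau a_1$. Then $G$ becomes $\tau^2G'$, with $G'$ polynomial in $\tau$. Since $I_d$ has degree $d$ and weight $d$, we get $\tau^dI_d(G)=\tau^{2d}I_d(G')$.
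\end{proof}

\subsection{The six lines of a fibre}
From now on we set $v=1$ and $s=1$, and write $G_t$ for the cubic $G(1,t;x)$. Fix a general $x\in\CC^2$. The conics $f_1,f_2$ in the plane with coordinates $(z_3,z_4)$ meet in the four distinct points of $\phi^{-1}(x)$. The symmetric matrix of $f_1-tf_2$ has determinant
$$\det\begin{pmatrix}1&0&-ta_2\\0&-t&a_1\\-ta_2&a_1&c_1-tc_2\end{pmatrix}=-G_t(x).$$
So $G(\,\cdot\,;x)$ has three distinct roots in $\PP^1$, and the branch curve of $\phi$ is the envelope of the cubics $G_t$. The root $0$ occurs only if $a_1\equiv0$, and the root $\infty$ only if $a_2\equiv0$.

Define
$$q(\tau):=a_1+\tau z_3-\tau^2z_4-\tau^3a_2 .$$
For $t=\tau^2$, direct expansion gives
\begin{equation}\label{factor}
t\,(f_1-tf_2)=G_t-q(\tau)\,q(-\tau).
\end{equation}
Hence the singular conic belonging to a root $t=\tau^2\neq0,\infty$ consists of the two lines $q(\tau)=0$ and $q(-\tau)=0$.

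\begin{lemma}\label{trace}
For general $x$,
$$\sum_{P\in\phi^{-1}(x)}\frac1{|z_3z_4-a_1a_2|^2}\;=\;4\sum_{t}\frac{|t|}{|\partial_tG|^2},$$
where the second sum runs over the roots $t\neq0,\infty$ of $G_t(x)$.
\end{lemma}

\begin{proof}
This is an identity in the four numbers $a_i(x),c_i(x)$. The summand on the right tends to $0$ when a simple root tends to $0$ or $\infty$. So by continuity we may assume that the four numbers are general.

At a point $P$ of the fibre, \eqref{factor} reads $G_{\tau^2}=q(\tau)q(-\tau)$. At a root $\tau$ of $q$ we therefore have
$$2\tau\,\partial_tG=q'(\tau)\,q(-\tau)=2q'(\tau)\,(a_1-\tau^2z_4).$$
Apply the residue theorem to $\tau^2d\tau/\big(q(\tau)(a_1-\tau^2z_4)\big)$. It has no pole at infinity, and its residue at each root of $a_1-\tau^2z_4$ is $-1/(2(z_3z_4-a_1a_2))$. Thus
\begin{equation}\label{residue}
\frac1{z_3z_4-a_1a_2}=\sum_{q(\tau)=0}\frac{\tau}{\partial_tG}.
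\end{equation}
The three roots of $q$ are square roots of the three roots of $G$, with product $a_1/a_2$. The four points $P$ correspond to the four possible choices of signs. Summing the squared absolute values of \eqref{residue} over these choices, the mixed terms cancel.
\end{proof}

\subsection{Proof of (I)}
The form
$$\omega:=\frac{dx_2\wedge dx_3}{z_3z_4-a_1a_2}$$
spans $H^0(S,K_S)$, so $\int_S|\omega|^2<\infty$.

The restriction of $G_t$ to $\{x_1=0\}$ is $t(\bar c_1-t\bar c_2)$. Hence the cubics $G_t$ have no fixed component, and $G_t\not\equiv0$ for $t\neq0,\infty$. Since $G(\,\cdot\,;x)$ has distinct roots for general $x$, the general $G_t$ is reduced.

Let $\omega_t$ be the residue of $dx_2\wedge dx_3/G_t$ on the curve $G_t=0$. On the surface $G=0$ we have $dx_2\wedge dx_3/\partial_tG=\pm\, dt\wedge\omega_t$. Integrating Lemma \ref{trace} over the plane gives
\begin{equation}\label{volume}
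\int_S|\omega|^2=4\int_{\CC}|t|\Big(\int_{G_t=0}|\omega_t|^2\Big)|dt|^2 .
\end{equation}
On a reduced singular cubic the residue form has a pole on the normalization, and the inner integral is infinite. So the general $G_t$ is smooth, that is, $4A^3+27B^2\not\equiv0$.

A smooth cubic form can be brought to Weierstrass form by a substitution of determinant $1$. This preserves the invariants and the residue form. So $(G_t=0,\ \tau\omega_t)$, where $\tau^2=t$, is isomorphic to the curve $\eta^2=\xi^3+A(t)\xi+B(t)$ with the form $d\xi/2\eta$. Formula \eqref{volume} now says that
$$\Omega:=dt\wedge d\xi/2\eta$$
is square integrable on the Weierstrass surface.

Suppose that $A,B$ vanish to orders $\geq4$, $\geq6$ at a point of $\PP^1$ with local parameter $u$. Up to a unit, $\Omega$ equals $u^{-1}du\wedge d\xi'/2\eta'$, where $(\xi',\eta')$ satisfy a Weierstrass equation with bounded coefficients. The area of the fibres for $d\xi'/2\eta'$ is then bounded below, and the integral diverges. This is a contradiction, so $(A,B)\in\sW$. \qed

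\section{The correspondence between $S$ and $Y$: proof of (III).}

Let $\Sigma$ be a smooth projective model of the irreducible surface
$$\{(x,\tau)\in\PP^2\times\CC^*\mid G_{\tau^2}(x)=0\},$$
and let $\iota$ be the involution $\tau\mapsto-\tau$. The equation $q(\tau)=0$, together with equality of the points $x$, defines a correspondence $Z$ from $S$ to $\Sigma$. It sends a point to the lines passing through it.

Next we define a rational map $\psi:\Sigma\dashrightarrow Y$. Let $h$ be the class of a line section of $G_{\tau^2}$. Send a point $Q$ of this cubic to the class $3Q-h$ in its Jacobian. Then identify the Jacobian with the fibre of $Y$ over $t=\tau^2$, by the unique isomorphism carrying $\tau\omega_t$ to $d\xi/2\eta$. The map $\psi$ has degree $18$, and $\psi\circ\iota=(-1)\circ\psi$.

We set
$$\Gamma:=\psi\circ Z .$$
The group $A_0$ is a birational invariant, generated by differences of points in any dense open set. So it is enough to compute with general points.

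\begin{lemma}\label{Z}
On $A_0(S)$ and $A_0(\Sigma)$ we have
$$Z^tZ=2,\qquad ZZ^t=1-\iota,\qquad \iota Z=-Z .$$
\end{lemma}

\begin{proof}
Let $\pi:\Sigma^+\dashrightarrow\PP^2$ be the covering of degree $6$ whose points are the pairs of points in a fibre of $\phi$, that is, the six lines. Extend $\iota$ by exchanging complementary pairs, and extend $Z$ by sending a point to the three pairs containing it. Counting in a set of four elements gives
$$Z^tZ=2+\phi^*\phi_*,\qquad ZZ^t=1-\iota+\pi^*\pi_*,\qquad (1+\iota)Z=\pi^*\phi_* .$$
Since $A_0(\PP^2)=0$, this proves the lemma when $a_1a_2\not\equiv0$, for then $\Sigma^+$ is birational to $\Sigma$.

If $a_1\equiv0$, then $\Sigma^+$ has the further component $z_3^2+c_1(x)=0$. This is a cubic surface dominated by the regular surface $S$. Hence it is rational, and contributes nothing to $A_0$. The same holds if $a_2\equiv0$.
\end{proof}

\begin{lemma}\label{psi}
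On $A_0(\Sigma)$ and $A_0(Y)$ we have
$$\psi^*\psi_*=9(1-\iota),\qquad \psi_*\psi^*=18,\qquad \iota\psi^*=-\psi^* .$$
\end{lemma}

\begin{proof}
The fibre of $\psi$ through $(Q,\tau)$ consists of two sets of nine points.
\begin{itemize}
\item The translates of $Q$ by $3$-torsion, over $\tau$. Their sum is linearly equivalent to $9Q$ on the cubic.
\item The points $Q'$ with $3Q'-h\equiv h-3Q$, over $-\tau$. Their sum is linearly equivalent to $6h-9Q$.
\end{itemize}
The class of $h$ in $CH_0(\Sigma)$ does not depend on $\tau\in\PP^1$. This gives the first formula, and the second is the degree of $\psi$.

For $R\in Y$, the cycle $R+(-R)$ is equivalent to twice a point of the zero section, which is a rational curve. So $-1$ acts on $A_0(Y)$ as $-1$, whence the third formula.
\end{proof}

Combining the two lemmas,
$$\Gamma^t\Gamma=9\,Z^t(1-\iota)Z=36,\qquad \Gamma\Gamma^t=\psi_*(1-\iota)\psi^*=36$$
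on $A_0(S)$ and $A_0(Y)$ respectively.

By the theorem of Bloch and Srinivas \cite{bs}, the cycles $\Gamma^t\Gamma-36\Delta_S$ and $\Gamma\Gamma^t-36\Delta_Y$ are rationally equivalent, over $\QQ$, to cycles with no component dominating both factors. Such cycles act as zero on the transcendental cohomology, and on the transcendental motive \cite{kmp}. So $\frac16\Gamma$ and $\frac16\Gamma^t$ are mutually inverse isomorphisms of both. On cohomology they are adjoint for the intersection forms, hence they are isometries. This proves (III). \qed

\begin{proof}[Proof of Corollary \ref{motivic}]
By (III), the given isometry becomes a Hodge isometry $T(Y)\ra T(Y')$. By Witt's theorem it extends to a Hodge isometry $H^2(Y,\QQ)\ra H^2(Y',\QQ)$. Every such isometry between projective K3 surfaces is algebraic \cite{buskin}, and is induced by an isomorphism of Chow motives \cite{huy}.

For the last assertion, the motive of $S$ is the sum of its transcendental part and of Tate motives, whose number depends only on $\dim T(S)$.
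\end{proof}

\section{End of the proof of (II): vanishing cycles and the integral structure.}

It is convenient to enlarge $\sV$ to the space $\sV^+$ in which $f_1$ may also contain the monomial $v^3z_3$, and $f_2$ the monomial $v^3z_4$. Completing squares identifies $\sV^+$ with $\sV\times\CC^2$, without changing the surfaces.

In the chart $v=1$, which is $\CC^4$, the space $\sV^+$ is stable under adding to $f=(f_1,f_2)$ any pair of affine linear functions. We denote by $O_f\cong\CC^{10}$ the set of pairs obtained from $f$ in this way.

Assume that $\bar c_1\bar c_2$ has six distinct roots. Then the curve $C=\{v=0\}$ is smooth and is the same for all members of $O_f$, and these are all smooth along $C$.

\begin{lemma}\label{nodes}
Under this assumption:

(i) the members of $O_f$ with a singularity other than a node form a set of codimension at least $2$;

(ii) the singular members form an irreducible hypersurface $\sD$, whose general point has exactly one node.
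\end{lemma}

\begin{proof}
Consider the triples $(g,p,[\la])\in O_f\times\CC^4\times\PP^1$ such that
$$g(p)=0,\qquad d(\la_1g_1+\la_2g_2)(p)=0 .$$
For fixed $(p,[\la])$ these are $6$ independent affine linear conditions on $g$. So the triples form an irreducible variety of dimension $9$.

The point $p$ is a node if $dg(p)$ has rank $1$ and the Hessian of $\la_1g_1+\la_2g_2$ is nondegenerate on $\ker dg(p)$. This Hessian does not depend on $g\in O_f$. It is nondegenerate for general $(p,\la)$, as one sees by taking $(x_2,x_3)$ large. Moreover $\ker dg(p)$ runs through all hyperplanes as $g$ varies. Hence the general triple is a node, and the others form a set of dimension at most $8$. This proves (i), and that $\sD$ is an irreducible hypersurface.

Let $g$ be a general point of $\sD$, and let $(g,p,[\la])$ be a triple over it. The tangent hyperplane to $\sD$ at $g$ is
\begin{equation}\label{tangent}
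\{\delta g\mid \la_1\,\delta g_1(p)+\la_2\,\delta g_2(p)=0\}.
\end{equation}
It determines $(p,[\la])$, so the node is unique.
\end{proof}

\begin{proposition}\label{vanishing}
Let $S=X$ be smooth. Then $\Lambda_S$ is generated by classes $\delta$ with $\delta^2=-2$ whose reflections belong to the monodromy group of the family of smooth surfaces \eqref{normal}.
\end{proposition}

\begin{proof}
We may take $f$ general. Choose general constants $(\alpha,\beta)$, and consider the line of surfaces $X_u=\{f=u\,(\alpha,\beta)\}$, $u\in\CC$, in $O_f$. By Lemma \ref{nodes} and \eqref{tangent}, it meets $\sD$ transversally, in surfaces with one node.

The affine parts $X_u\setminus C$ are the fibres of the function $u$ on the smooth threefold
$$V:=\{\beta f_1-\alpha f_2=0\}\subset\CC^4 .$$
The part of highest weight of this equation is $\beta z_3^2-\alpha z_4^2+\beta\bar c_1-\alpha\bar c_2$, which has an isolated singularity. So $V$ has the homotopy type of its Milnor fibre, a bouquet of $3$-spheres, and $H_2(V,\ZZ)=0$.

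The pairs $(X_u,C)$ are all smooth near $C$, so the function $u$ is topologically locally trivial at infinity. Its critical points are nondegenerate. By Lefschetz theory \cite{lamotke}, $H_3(V,S\setminus C;\ZZ)$ is generated by thimbles. It maps onto $H_2(S\setminus C,\ZZ)$, which is therefore generated by vanishing cycles.

Finally, the image of $H_2(S\setminus C,\ZZ)$ in $H_2(S,\ZZ)$ is $C^\perp=\Lambda_S$. The assertion on reflections is the Picard--Lefschetz formula.
\end{proof}

\begin{proof}[Proof of (II)]
By (F1) the map $\sP$ is dominant. So for very general $S$ we have $T(S)=\Lambda_S\otimes\QQ$, of dimension $20$. By (III), $T(Y)$ also has dimension $20$, hence equals $\Lambda_Y\otimes\QQ$.

Over a dense Zariski open set $\sU'\subset\sU$, the surfaces $S$ and $Y$ form smooth families, and the cycles $\Gamma$ form an algebraic family. Thus $\frac16\Gamma^t$ gives an isometry of local systems
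$$\theta:\Lambda_Y\otimes\QQ\ra\Lambda_S\otimes\QQ .$$
The lattice $\Lambda':=\theta(\Lambda_Y)$ is even, unimodular, and invariant under monodromy. Shrinking the base to $\sU'$ does not change the monodromy group.

Let $\delta$ be as in Proposition \ref{vanishing}, and let $\delta'$ generate $\Lambda'\cap\QQ\delta$. By unimodularity there is $y\in\Lambda'$ with $y\cdot\delta'=1$. The reflection in $\delta$ sends $y$ to
$$y-\frac{2}{\delta'^2}\,\delta'\in\Lambda' .$$
So $\delta'^2$ divides $2$. Being even and negative, it equals $-2$, and $\delta=\pm\delta'\in\Lambda'$. Hence $\Lambda_S\subset\Lambda'$, and equality holds because $\Lambda_S$ is unimodular.

Therefore $S$ and $Y$ have the same period point over $\sU'$. By (I), both period points are defined and continuous on all of $\sU$. So they agree everywhere. The last assertion of (II) follows from (F2).
\end{proof}

\section*{Part II: the image and the fibres of the period map}

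\section{The period map omits no divisor: proof of (IV).}

The formula \eqref{AB} makes sense on the whole affine space $\sV$, including at very singular surfaces. This is what we exploit.

\begin{defin}
The {\bf principal part} of a point of $\sV$ is $(\bar a_1,\bar a_2,\bar c_1,\bar c_2)\in\CC^{12}$. It is {\bf good} if $\bar c_1\bar c_2$ has six distinct roots and $H^0(C,\Omega^1_X|_C)=0$.
\end{defin}

The definition makes sense, because $\Omega^1_X|_C$ depends only on the equations \eqref{normal} modulo $v^2$.

Let $X$ be a canonical model with $\bar c_1\bar c_2$ squarefree. Contraction with $\omega$ gives the exact sequence
$$0\ra T_S\ra\Omega^1_S\ra\Omega^1_S|_C\ra0 .$$
Since $H^0(\Omega_S^1)=0$, the kernel of the differential $H^1(T_S)\ra H^1(\Omega^1_S)$ of the period map is $H^0(\Omega^1_X|_C)$. We draw two conclusions:
\begin{enumerate}
\item by (F1), the good principal parts form a dense open set;
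\item a $(1,1)$-surface with good principal part is an isolated point of its fibre of $\sP$.
\end{enumerate}

\begin{proof}[Proof of (IV)]
By (II), the image of $\sP$ is constructible. So it suffices to show that it contains the general point of each irreducible divisor $D\subset\fF$.

By (F2), the inverse image of $D$ in $\sW$ is the zero set of a polynomial $F(A,B)$ which is semi-invariant under $GL(2,\CC)$. In particular
$$F(\la^2A,\la^3B)=\la^kF(A,B)\quad\text{for some }k>0 .$$
Substituting \eqref{AB} we get a polynomial $\varphi$ on $\sV$. It is not identically zero, since $\sP$ is dominant.

\medskip

{\bf Claim:} $\varphi$ vanishes at some point with good principal part.

\medskip

Assume the contrary. The points with a given good principal part form an affine space, on which the polynomial $\varphi$ has no zero and is therefore constant. So $\varphi$ depends only on the principal part.

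We may then compute $\varphi$ assuming that the $a_i,c_i$ do not involve $x_1$. In this case
$$G=x_1Q(x_2,x_3)+c(x_2,x_3),\qquad Q=s^3\bar a_1^2-t^3\bar a_2^2 .$$
The substitution $\mathrm{diag}(\mu^{-2},\mu,\mu)$ has determinant $1$. Letting $\mu\ra0$ we see that $I_d(G)=I_d(x_1Q)$. This is an invariant of degree $d$ of the binary quadric $Q$, hence equals $\kappa_d\,\mathrm{disc}(Q)^{d/2}$ for a constant $\kappa_d$.

Let $\Delta$ be the determinant of the two linear forms $\bar a_1,\bar a_2$. Normalize the discriminant so that $\mathrm{disc}(Q)=(st)^3\Delta^2$, and put
$$(A_*,B_*):=\big(\kappa_4(st)^4,\ \kappa_6(st)^6\big).$$
Then $(A,B)=(\Delta^4A_*,\Delta^6B_*)$. Therefore, on all of $\sV$,
\begin{equation}\label{phi}
\varphi=F(A_*,B_*)\,\Delta^{2k},\qquad F(A_*,B_*)\neq0 .
\end{equation}

Now take the point $a_1=a_2=0$, $c_1=x_1x_2^2$, $c_2=x_1x_3^2$. Here
$$G=x_1(s^2t\,x_2^2-st^2x_3^2),$$
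and the quadric has discriminant $(st)^3$. So $(A,B)=(A_*,B_*)$, and $\varphi\neq0$ at this point. But $\Delta=0$, which contradicts \eqref{phi}. The Claim is proved.

\medskip

Let $N$ be a component of $\{\varphi=0\}$ containing a point with good principal part. It has dimension $25$. By Lemma \ref{nodes}(i), its general point is a surface with at most nodes, hence lies in $\sU$.

The fibres of $\sU\ra\fM$ have dimension $8$. Indeed, a normal form of a given surface is determined, up to finite ambiguity, by the choice of $v$, of $x_2,x_3$ and of the scales of $z_3,z_4$, modulo the weighted action of $\CC^*$.

So $N\cap\sU$ has an image of dimension at least $17$ in $\fM$. By conclusion (2) above, its image in $\fF$ also has dimension at least $17$. This image is contained in $D$, hence is dense in $D$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{NS}]
Apply (IV) to the divisor of periods orthogonal to a primitive vector of $\Lambda$ of square $-2n$, and use $H^2(S,\ZZ)=\ZZ K_S\oplus\Lambda_S$.
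\end{proof}

\section{Explicit equations for the deformations with constant periods of surfaces with a genus $2$ pencil.}

By \cite{cr}, the surfaces with a genus $2$ pencil are dense in the irreducible $15$-dimensional subvariety $\fN_2'\subset\fM$ where one of the linear forms $a_i$ vanishes. After exchanging indices we take $a_2=0$.

Then $G$ is $s$ times a quadratic pencil of cubics, so $s^2$ divides $A$ and $s^3$ divides $B$. If $c_2$ is smooth, $Y$ has a fibre of type $I_0^*$ at $t=\infty$. The pairs $(A,B)$ with this divisibility have $7+10-3=14$ moduli. So all fibres of $\sP|_{\fN_2'}$ have positive dimension. That involutions produce such fibres was shown by Usui \cite{usui}; Theorem \ref{main} lets us write them down.

We allow the linear form $x_1$ to move, and call it $\ell$. We also write $a:=a_1$, so that
$$G_t=\ell a^2+t\,c_1-t^2c_2 .$$
Assume that $\ell$ and $a$ are independent, and that their common zero $o$ does not lie on $c_1$. By Euler's formula there is a unique vector $u\in\CC^3$ with
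$$\ell(u)=0,\qquad a(u)=1,\qquad (\partial_uc_1)(o)=0 .$$
Write $\partial_uc_1=a\,m+\ell\,b$, with linear forms $m,b$ which depend locally holomorphically on the data.

\begin{proposition}
Let $(\ell,a,c_1,c_2)$ as above define a $(1,1)$-surface. The local solution through this point of the system
\begin{equation}\label{flow}
\dot\ell=\tfrac12m,\qquad \dot a=\tfrac14b,\qquad \dot c_1=-c_2-\tfrac12a\,\partial_uc_2,\qquad \dot c_2=0
\end{equation}
is a family of surfaces in $\fN_2'$ which has constant periods and is not isotrivial.
\end{proposition}

\begin{proof}
Let $\Theta:=a\,\partial_u$. This is a linear vector field of trace $1$, and $\Theta(\ell a^2)=2\ell a^2$. Comparing the coefficients of $1,t,t^2$, the system \eqref{flow} gives
$$\dot G=\partial_tG+\frac{\Theta G-2G}{2t}.$$
Since $I_d$ has degree $d$ and weight $d$, we get
$$\dot I_d=\partial_tI_d-\frac d{2t}\,I_d,$$
that is, $\dot A=\partial_tA$ and $\dot B=\partial_tB$. So at time $r$ the pair of invariants is $\big(A(t+r),B(t+r)\big)$. By (II) the periods are constant.

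An isomorphism between two surfaces in normal form multiplies $f_1,f_2$ by constants, and possibly exchanges them. So the surface determines the elliptic K3 surface $Y$ together with the unordered pair of points $\{0,\infty\}$ of its base. At time $r$ this pair has moved to $\{r,\infty\}$.

The fibration on $Y$ has at least three singular fibres, so only finitely many automorphisms of $\PP^1$ preserve it. Hence each isomorphism class occurs for only finitely many $r$.
\end{proof}

\begin{remark}
For Kynev's surfaces, $a_1=a_2=0$. Then $Y$ is the Jacobian fibration of the pencil $\langle c_1,c_2\rangle$, quadratically twisted at the two members $c_1,c_2$. The classical K3 partner, the double plane branched on $c_1c_2$, is the corresponding quadratic base change of the pencil. It is $Y$ which carries the integral Hodge structure of $S$ and deforms with $S$ over the whole moduli space.
\end{remark}

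\end{document}
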